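\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{thmmain}{Theorem}
\renewcommand{\thethmmain}{\Alph{thmmain}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Mob}{Mob}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\lk}{lk}

\begin{document}

\title[Rational models of exotic spheres]{Rational models of exotic spheres arising from Dehn surgeries along thin links.}
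\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a criterion for a Dehn surgery along a link of codimension two in $\Sp^n$ to be realised by a smooth complete variety which is rational over $\R$. We then construct links satisfying this criterion in small neighbourhoods of rational curves. As an application, every homotopy sphere of dimension $n\geq5$ which bounds a parallelisable manifold is the real locus of such a variety. This proves the nonprojective Nash conjecture for all Milnor and Kervaire spheres. For the Kervaire spheres, the variety can be chosen projective.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

Let $M$ be a closed connected smooth manifold of dimension $n$. By the theorems of Nash \cite{Nas52} and Tognoli \cite{Tog73}, it is diffeomorphic to the real locus of a smooth real projective variety, and Nash conjectured that this variety can be taken birational to $\PP^n$ over $\R$. This fails for every $n\geq2$. Counterexamples follow from the work of Comessatti for surfaces \cite{Com14}, of Koll\'ar for threefolds \cite{Kol98}, and of Viterbo and Eliashberg, who excluded hyperbolic manifolds in all dimensions $n\geq3$ (see \cite{Kha02}). The topological form of the conjecture is nevertheless true: $M$ is related to $\PP^n(\R)$ by differentiable blow-ups and blow-downs \cite{BM92,Mik97}. Koll\'ar then showed that, in dimension three, projectivity is the only obstacle. Every closed connected $3$-manifold is the real locus of a compact Moishezon manifold birational to $\PP^3$ \cite{Kol02}. We call the same statement in arbitrary dimension $n\geq3$ the \emph{nonprojective Nash conjecture}, and refer to \cite{Man14} for a survey of these variants. In high dimensions it is open.

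This article concerns the case where $M$ is homeomorphic to a sphere, so that only the smooth structure is at stake. A \emph{rational model} of $M$ will be a smooth complete real algebraic variety $X$, birational to $\PP^n$ over $\R$, such that $X(\R)$ is diffeomorphic to $M$. We require $X$ to be a scheme, which is stronger than being a Moishezon manifold. Our main result is the following.

\begin{thmmain}[see Theorem~\ref{th:spheres}]\label{main:A}
Let $\Sigma$ be a homotopy sphere of dimension $n\geq5$ which bounds a parallelisable manifold. Then $\Sigma$ has a rational model. If $n\not\equiv3\pmod4$, this model can be chosen projective.
\end{thmmain}

These spheres form the group $bP_{n+1}$ of Kervaire and Milnor, which is recalled in Section~\ref{sec:prelim}. For instance, Theorem~\ref{main:A} covers all $28$ oriented homotopy spheres of dimension $7$ and all $992$ of dimension $11$. The same construction gives a second family of examples.

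\begin{thmmain}[see Theorem~\ref{th:five}]\label{main:B}
Every closed simply connected $5$-manifold whose second homology group is finite of odd order has a rational model.
\end{thmmain}

The basic topological operation is a Dehn surgery with coefficient $\pm1/2$. In dimension three, it is a \emph{d\'echirure} of Benedetti and Marin \cite{BM92}, and Koll\'ar realises it by flopping a rational curve \cite{Kol02}. We perform it in families, along submanifolds $\Sp^{k-1}\times\Sp^{k-1}\times\Sp^1$ of $\Sp^{2k+1}$. For one submanifold in standard position, it is given by a twisting map, of the kind used on $\Sp^2$ by Huisman and Mangolte \cite{HM09} and by Koll\'ar and Mangolte \cite{KMa09}, and it returns the standard sphere. New manifolds appear when several copies are linked.

The difficulty is to perform these surgeries simultaneously. The complexified components of the link have codimension two. In a threefold they are curves, which can be made disjoint, but in higher dimension they intersect, and the scheme obtained by gluing need not be separated. Our main algebraic tool, Theorem~\ref{th:gluing}, shows that it is enough to control the complexifications of the \emph{real} circles along which the surgery is performed. We obtain this control by making each component very thin around a rational curve. General position for curves then deals with everything except finitely many real crossings, and these are described by an explicit affine model. The linking numbers created at the crossings can be prescribed, and this produces parallelisable coboundaries of every signature divisible by $8$ (Theorem~\ref{th:forms}).

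We do not settle the nonprojective Nash conjecture for arbitrary manifolds. Our surgeries always produce boundaries of parallelisable manifolds, so they do not reach the homotopy spheres outside $bP_{n+1}$. We also make no projectivity claim when $n\equiv3\pmod4$. The table below summarises the three cases of Theorem~\ref{main:A}.

\medskip
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|c|}
\hline
Dimension $n\geq5$ & $bP_{n+1}$ & Construction & Rational model\\
\hline
even & trivial & quadric & projective\\
\hline
$n\equiv1\pmod4$ & of order at most $2$ & plumbing & projective\\
\hline
$n\equiv3\pmod4$ & finite cyclic & Dehn surgery & complete\\
\hline
\end{tabular}
\end{center}

\section{Rational models and homotopy spheres.}\label{sec:prelim}

A \emph{variety} is an integral separated scheme of finite type over $\R$, and \emph{rational} means rational over $\R$. For a real or complex vector $x$, the symbol $|x|^2$ denotes the polynomial $\sum x_i^2$. The symbol $\approx$ denotes diffeomorphism. Completeness will be obtained from the following standard observation.

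\begin{lem}\label{lem:completion}
Let $X$ be a smooth rational variety whose real locus is compact. Then $X(\R)$ has a rational model, which can be chosen projective if $X$ is affine.
\end{lem}

\begin{proof}
By \cite{Nag62,Hir64}, $X$ is open in a smooth complete variety $\overline X$, which can be taken projective if $X$ is affine. As $\overline X$ is smooth, the real points of a proper closed subvariety are nowhere dense in $\overline X(\R)$. Thus $X(\R)$ is both dense and closed in $\overline X(\R)$.
\end{proof}

Let $Q\subset\PP^{n+1}$ be the projective closure of the unit sphere, so that $Q(\R)=\Sp^n$. A \emph{birational diffeomorphism} is a real birational self-map of $Q$ which, together with its inverse, is defined at every real point. We write $\Mob=\mathrm{SO}(n+1,1)^\circ$ for the M\"obius group. It is transitive on pairs of distinct points of $\Sp^n$, and its complexification is transitive on $Q(\C)$.

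We use Kleiman's theorem \cite{Kle74} in the following form. If a connected complex algebraic group acts transitively on a variety $O$, and $Y,Y'\subset O$ are closed subsets with $\dim Y+\dim Y'<\dim O$, then a general translate of $Y$ misses $Y'$. When the group is defined over $\R$, a general element may be chosen real and arbitrarily close to the identity, because such elements are Zariski dense.

For $n\geq5$, let $bP_{n+1}$ be the group of oriented diffeomorphism classes of homotopy $n$-spheres which bound compact parallelisable manifolds. We need the following facts; see \cite[\S\S5--8]{KM63} and \cite[Chapter~X]{Kos93}.
\begin{enumerate}
\item If $n$ is even, then $bP_{n+1}$ is trivial.
\item If $n=2m-1$ with $m$ odd, then $bP_{n+1}$ has order at most $2$. It is generated by the \emph{Kervaire sphere}, the boundary of the plumbing of two copies of the tangent disc bundle of $\Sp^m$.
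\item If $n\equiv3\pmod4$, the signature of a parallelisable coboundary of $\Sigma\in bP_{n+1}$ is divisible by $8$, and it determines $\Sigma$.
\end{enumerate}

\section{Algebraic Dehn surgery.}

\subsection{Twisting maps.}

Let $\Pi\subset\R^{n+1}$ be an oriented plane, and write the points of $\R^{n+1}$ as $(z,y)\in\C\times\Pi^\perp$. A nonzero polynomial $f$ in $y$ with complex coefficients defines the \emph{twisting map}
\[
\tau_f(z,y)=\left(z\,\frac{f(y)}{\bar f(y)},\,y\right).
\]
This is a real birational self-map of $Q$ with inverse $\tau_{\bar f}$. It is a local isomorphism at every real point where $f\neq0$. The next lemma adapts the interpolation technique of \cite{HM09,HM10}.

\begin{lem}\label{lem:frames}
Let $q_1,q_2\in\Sp^n$ with $q_1\neq\pm q_2$, and let $R_l\in\mathrm{SL}(T_{q_l}\Sp^n)$ for $l=1,2$. There is a birational diffeomorphism which fixes each $q_l$ and has derivative $R_l$ there.
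\end{lem}

\begin{proof}
By symmetry and composition, we may assume that $R_2$ is the identity. Let $v\in T_{q_1}\Sp^n$ be a unit vector such that the plane $\Pi=\langle q_1,v\rangle$ does not contain $q_2$. This excludes only one line of $T_{q_1}\Sp^n=\R v\oplus\Pi^\perp$. Given a linear form $\ell$ on $\Pi^\perp$, choose a real polynomial $P$ on $\Pi^\perp$ with $P(0)=0$ and $dP_0=\ell/2$, which vanishes to order two at $y(q_2)\neq0$. Then $\tau_{1+\ii P}$ is a birational diffeomorphism fixing $q_1$ and $q_2$. Its derivative is the identity at $q_2$ and the transvection $x\mapsto x+\ell(y(x))v$ at $q_1$. As $v$ runs through a basis, these transvections generate the special linear group.
\end{proof}

\subsection{The standard surgery.}\label{sec:standard}

From now on, $n=2k+1$ with $k\geq2$. We use coordinates $[w:z_1:z_2:y]$, with $y=(a,b)\in\A^k\times\A^k$, in which
\[
Q=\{z_1^2+z_2^2+|y|^2=w^2\}.
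\]
Real points are normalised by $w=1$. Put
\[
B=\{|a|^2=|b|^2=1\}\approx\Sp^{k-1}\times\Sp^{k-1}\subset\R^{2k},
\]
and let $B_\C\subset\C^{2k}$ be defined by the same equations. For $0\leq\eps<1/2$, set
\[
f_1=|a|^2-\eps^2w^2,\qquad f_2=|b|^2-\eps^2w^2,\qquad f=f_1+\ii f_2,\qquad\bar f=f_1-\ii f_2,
\]
and consider the following subsets of $Q(\C)$:
\begin{align*}
Z_\eps&=\{(z,y)\in\Sp^n\mid y\in\eps B\},\\
T_\eps&=\{y=\eps w\beta\ \text{ for some }\beta\in B\},\\
\Delta_\eps&=\{f_1=f_2=0\}\cup\{f_1^2+f_2^2=z_1^2+z_2^2=0\}.
\end{align*}
Thus $Z_\eps$ is a union of circles, and $T_\eps$ is the union of the complex conics containing them. The set $\Delta_\eps$ is Zariski closed of codimension two, and its real locus is $Z_\eps$. For $\eps=0$, the set $T_0$ is the single conic $C=\{y=0\}$, and $Z_0=C(\R)$.

Let $\eps>0$ and $\tau=\tau_f$. With $\zeta=z_1+\ii z_2$ and $\zeta'=z_1-\ii z_2$, we have
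\begin{equation}\label{eq:tau}
\tau[w:\zeta:\zeta':y]=[wf\bar f:\zeta f^2:\zeta'\bar f^{\,2}:yf\bar f].
\end{equation}
In particular, $\tau$ is defined outside $\Delta_\eps$.

A small rotation-invariant tubular neighbourhood $N$ of $Z_\eps$ in $\Sp^n$ is identified with $B\times V$, where $V=\Sp^1\times\D^2$, by the coordinates
\[
\beta=(a/|a|,\,b/|b|),\qquad\theta=\arg z,\qquad f.
\]
On $N\setminus Z_\eps$, we have $\tau(\beta,\theta,f)=(\beta,\theta+2\arg f,f)$. Removing $Z_\eps$ and gluing $N$ back through $\tau$ is therefore the product with $B$ of a Dehn surgery on the core of $V$. If $\mu$ is the meridian of $V$ and $\lambda$ is the longitude on which $f$ is constant, the new meridian is $\mu-2\lambda$.

\subsection{Surgery along a link.}

Let $g_1,\dots,g_m$ be birational diffeomorphisms such that the submanifolds $Z^j=g_j(Z_\eps)$ are disjoint. The \emph{surgered manifold} is obtained from $\Sp^n\setminus\bigcup_jZ^j$ by attaching $m$ copies of $N$, the $j$-th one through the map $g_j\tau^{-1}$ on $N\setminus Z_\eps$.

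\begin{thm}\label{th:gluing}
Let $0<\eps<1/2$, and let $g_1,\dots,g_m$ be birational diffeomorphisms. Suppose that, for all $i\neq j$,
\begin{equation}\label{eq:star}
g_j^{-1}g_i\text{ is defined at every point of }T_\eps\text{ and maps }T_\eps\text{ into }Q(\C)\setminus\Delta_\eps.\tag{$*$}
\end{equation}
Then the $Z^j$ are disjoint, and the surgered manifold has a rational model.
\end{thm}

\begin{rem}
The proof shows that every real point of this model has a Zariski neighbourhood isomorphic to an open subset of $Q$. It also shows why the complexifications of the $Z^j$ are allowed to meet: only the conics above real points of $B$ enter into \eqref{eq:star}.
\end{rem}

\begin{proof}
We drop the index $\eps$. The $Z^j$ are disjoint because $Z\subset T\cap\Delta$.

Let $Q_0=Q$ and $K=\R(Q_0)$. For $j\geq1$, let $Q_j$ be a copy of $Q$, regarded as a model of $K$ through $\varphi_j=\tau g_j^{-1}\colon Q_0\dashrightarrow Q_j$. Put
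\[
S_0=\Sp^n\setminus\bigcup_jZ^j\subset Q_0(\R),\qquad S_j=Z\subset Q_j(\R)\quad(j\geq1).
\]
We shall glue Zariski neighbourhoods of these sets.

\emph{Step 1: a blow-up along the circles.}
For $j\geq1$, let $U_j\subset Q_j$ be a Zariski neighbourhood of $S_j$ on which $w$ and $\zeta\zeta'$ do not vanish and the scheme $\{f_1=f_2=0\}$ is smooth. Let $\widehat U_j\to U_j$ be the blow-up of this scheme. Exchange $f$ and $\bar f$ in \eqref{eq:tau}, and divide by the square of a local equation of the exceptional divisor. This shows that $\tau^{-1}$ defines a morphism $\widehat U_j\to Q$. It sends the complex fibres over $S_j$ into $T$, and the exceptional divisor into $\{f_1=f_2=0\}\subset\Delta$. For distinct $i,j\geq1$, we deduce two facts.
\begin{enumerate}
\item[(a)] \emph{After shrinking $U_i$ around $S_i$, the map $\widehat U_i\dashrightarrow Q_j$ is a morphism.} Indeed, this map is $\tau\circ(g_j^{-1}g_i)\circ\tau^{-1}$. By \eqref{eq:star}, it is defined along the fibres over $S_i$, and $\widehat U_i\to U_i$ is proper.
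\item[(b)] \emph{If $E$ is an exceptional prime divisor of $\widehat U_i$, its centre on $Q_j$ misses $S_j$.} Let $E_i$ and $E_j$ be the centres of $E$ on $Q$, viewed as a model of $K$ through $g_i^{-1}$ and $g_j^{-1}$ respectively. Then $E_i\subset\Delta$. If the assertion failed, the centre of $E$ on $\widehat U_j$ would meet a fibre over $S_j$, so $E_j$ would contain a point of $T$. The map $g_i^{-1}g_j$ is defined at this point and sends it into $E_i$, which contradicts \eqref{eq:star}.
\end{enumerate}

\emph{Step 2: the graphs.}
For $0\leq i<j\leq m$, let $\Gamma_{ij}$ be the normalisation of the graph of $Q_i\dashrightarrow Q_j$. The exceptional locus of a projective birational morphism from a normal variety to a smooth variety has pure codimension one \cite[Corollary~2.63]{KMo98}. Hence both projections of $\Gamma_{ij}$ are local isomorphisms outside finitely many prime divisors, each of which is contracted by at least one projection. Call these divisors \emph{bad}. We claim that, for every bad divisor $D$, its centre on $Q_i$ misses $S_i$ or its centre on $Q_j$ misses $S_j$.

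If $i=0$, this holds because $\varphi_j$ is a local isomorphism at every point of $S_0$. Let $i,j\geq1$. Exchanging their roles if necessary, assume that $D$ is contracted in $Q_i$, and suppose that its centre meets $S_i$. By (a), $\widehat U_i$ maps properly and birationally onto the part of $\Gamma_{ij}$ above $U_i$. The strict transform of $D$ is then an exceptional divisor of $\widehat U_i$, and the claim follows from (b).

\emph{Step 3: gluing.}
For each bad divisor, remove a centre given by the claim from the corresponding model. Remove also the Zariski closures of the $Z^j$ from $Q_0$; their real loci are the $Z^j$. Finally, remove from $Q_j$ the centres considered in (b); they contain $\varphi_j(Z^i)$ for every $i\neq j$. We obtain open subsets $X_j\subset Q_j$ containing $S_j$.

The part of $\Gamma_{ij}$ above $X_i\times X_j$ now projects to both factors by open immersions, and its image in $X_i\times X_j$ is closed. Identifying the points of the $X_j$ which have the same local ring in $K$ therefore gives a separated scheme $X$. It is a smooth rational variety.

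We have $X_0(\R)=S_0$. For $j\geq1$, the set $X_j(\R)$ is a neighbourhood of $Z$, and each of its points outside $Z$ is identified with a point of $S_0$ by $g_j\tau^{-1}$. No point of $Z\subset X_j(\R)$ is identified with a point of another chart, because $\varphi_j(S_0)$ misses $Z$ and the $Z^j$ are disjoint. Thus $X(\R)$ is the surgered manifold. It is compact, and Lemma~\ref{lem:completion} applies.
\end{proof}

\section{Thin links along rational curves.}

In this section, we construct links satisfying \eqref{eq:star}. As $\eps$ tends to $0$, each component shrinks to the real locus of a rational curve. We begin with the picture seen, after rescaling, at a point where two such curves cross.

\subsection{Clasps in $\R^n$.}

Write the points of $\R^n$ as $(\theta,y)\in\R\times\R^{2k}$. Let $e$ be the last basis vector of $\R^k$, and put $y_0=(e,e)\in B$. For an affine automorphism $A$ of $\R^n$, write $y_A=y\circ A$ and consider the following conditions.
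\begin{enumerate}
\item[(C1)] The linear part of $y_A$ is injective on the plane $\R\times\R y_0$.
\item[(C2)] $y_A(\theta,\beta)\notin B_\C$ for all $\theta\in\C$ and $\beta\in B$.
\item[(C3)] $y_A(\theta,ty_0)\notin B$ for all $\theta\in\R$ and $t\geq1$.
\end{enumerate}

\begin{dfn}
A \emph{clasp} is an affine automorphism $A$ of $\R^n$ such that both $A$ and $A^{-1}$ satisfy \textup{(C1)--(C3)}.
\end{dfn}

By (C1), the real vector $\kappa=\partial y_A/\partial\theta$ is nonzero. The equation $|y_A(\theta,\beta)|^2=2$ is then quadratic in $\theta$ with leading coefficient $|\kappa|^2>0$, so its roots are bounded, locally uniformly in $A$. Condition (C1) likewise bounds the pairs $(\theta,t)$ which could violate (C3). By compactness, being a clasp is an open condition.

Let $H=H_{k-1}(B;\Z)$, with basis $\alpha_1=[\Sp^{k-1}\times\mathrm{pt}]$ and $\alpha_2=[\mathrm{pt}\times\Sp^{k-1}]$. For a clasp $A$ and $(k-1)$-cycles $\alpha,\alpha'$ in $B$, choose a chain $D_\alpha$ in $\R^{2k}$ bounded by $\alpha$ and define the intersection number
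\[
\ell_A(\alpha,\alpha')=A(\R\times D_\alpha)\cdot(\R\times\alpha').
\]
The intersection is compact because $\kappa\neq0$, and the cylinders $A(\R\times B)$ and $\R\times B$ are disjoint by (C2). Hence $\ell_A$ is a well-defined bilinear form on $H$, locally constant in $A$.

\begin{lem}\label{lem:clasp}
Let $r,r'\in\{1,2\}$, $s=\pm1$ and $d\in\R\setminus\{0\}$. There is a clasp $A$ of determinant $d$ such that $\ell_A(\alpha_r,\alpha_{r'})=s$ and $\ell_A$ vanishes on the three other pairs of basis vectors.
\end{lem}

We say that such a clasp has \emph{type} $(r,r',s)$.

\begin{proof}
Write $a=(u,a')$ and $b=(v,b')$, with $u,v\in\R$. Define $A$ by
\[
\tilde\theta=u,\qquad\tilde u=\theta,\qquad\tilde a'=4b',\qquad\tilde v=1-v-\frac{u+\theta}{4},\qquad\tilde b'=\frac{a'}{4}.
\]
This map is an involution, so it suffices to check the conditions for $A$. At the point $(\theta,ty_0)$, the vector $\tilde a$ has first coordinate $\theta$ and last coordinate $4t$. This gives (C1) and (C3).

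Suppose that (C2) fails at $(\theta,\beta)$. The equation $|\tilde b|^2=1$ gives $\tilde v^2=1-|a'|^2/16\in[15/16,1]$. Thus $\tilde v$ is real, and so is $\theta$. The equation $|\tilde a|^2=1$ now gives $|\theta|\leq1$ and $|b'|\leq1/4$, whence $v^2\in[15/16,1]$. Consequently $v+\tilde v$ lies within $1/10$ of $\{-2,0,2\}$. But $v+\tilde v=1-(u+\theta)/4$ lies in $[1/2,3/2]$, a contradiction.

We compute $\ell_A$. The class $\alpha_1$ bounds the disc $\{|a|\leq1,\ b=e\}$, above which $|\tilde a|\geq4$. Hence $\ell_A(\alpha_1,\cdot)=0$. The class $\alpha_2$ bounds the disc $\{a=(1,0),\ |b|\leq1\}$, above which $\tilde b'=0$. Representing $\alpha_1$ in the target by $\{\tilde b=e\}$, we get $\ell_A(\alpha_2,\alpha_1)=0$. Representing $\alpha_2$ in the target by $\{\tilde a=(1,0)\}$, we find the equations
\[
\theta=1,\qquad b'=0,\qquad\tfrac12-v=\pm1.
\]
They have exactly one solution with $|v|\leq1$, and it is transverse. Thus $\ell_A(\alpha_2,\alpha_2)=\pm1$.

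Precomposing with $v\mapsto-v$ changes the sign of $\ell_A$. Precomposing with $u\mapsto-u$, or with a positive dilation of $\theta$, leaves $\ell_A$ unchanged and adjusts the determinant. Composing on either side with the exchange of $a$ and $b$ gives the other values of $r$ and $r'$. All these maps preserve the set of clasps.
\end{proof}

\subsection{Configurations of rational curves.}

For a birational diffeomorphism $g$, let $\Delta(g)\subset Q(\C)$ be the set of points at which $g^{-1}$ is undefined or takes a value in $\Delta_0$. It is Zariski closed. We call $g$ \emph{tame} if it preserves the orientation of $\Sp^n$, is defined at every point of the conic $C$, and $\Delta(g)$ has codimension at least two. M\"obius transformations are tame. If $g$ is tame, the sets $g(C)$ and $\Delta(g)$ have the same real locus $g(C(\R))$, and only real points of $C$ are sent to real points.

For $p\in C(\R)$, let $p_\theta$ be its image under the rotation of angle $\theta$. The formula
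\[
\chi_p(\theta,y)=\big(\sqrt{1-|y|^2}\;p_\theta,\ y\big)
\]
defines a holomorphic chart of $Q(\C)$ centred at $p$, compatible with the real structure.

Consider a finite family $(g_j,\xi_j)$, where $g_j$ is tame and $\xi_j$ lies in the Lie algebra of $\Mob$, and put
\[
g_j^\eps=\exp(\eps\xi_j)\circ g_j,\qquad c_j=g_j(C(\R)).
\]
A \emph{crossing} is a point $q=g_i(p)=g_j(p')$ of $c_i\cap c_j$, with $i\neq j$. Let $L_i$ and $L_j$ be the derivatives at $0$ of $g_i\chi_p$ and $g_j\chi_{p'}$, and define the affine map
\[
A_q(x)=L_j^{-1}\big(L_ix+\xi_i(q)-\xi_j(q)\big).
\]
Exchanging $i$ and $j$ replaces $A_q$ by its inverse. For small $x\in\C^n$ and small $\eps>0$, Taylor's formula gives
\begin{equation}\label{eq:taylor}
\chi_{p'}^{-1}\circ(g_j^\eps)^{-1}\circ g_i^\eps\circ\chi_p(x)=\eps A_q(x/\eps)+O(\|x\|^2+\eps^2),
\end{equation}
where $\|\cdot\|$ is the Hermitian norm.

\begin{dfn}
The family $(g_j,\xi_j)$ is a \emph{configuration} if:
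\begin{enumerate}
\item for $i\neq j$, the set $g_i(C)\cap\Delta(g_j)$ consists of finitely many real points;
\item no point lies on three of the circles $c_j$;
\item $A_q$ is a clasp for every crossing $q$.
\end{enumerate}
\end{dfn}

The points in the first condition are exactly the crossings. By Kleiman's theorem, any number of general M\"obius transformations, with $\xi_j=0$, form a configuration without crossings.

\begin{prop}\label{prop:add}
Consider a configuration, two of its indices $j_1,j_2$, possibly equal, and two types of clasps. One can add to the configuration a member $(g,\xi)$ with exactly two crossings $q_1\in c_{j_1}$ and $q_2\in c_{j_2}$, at which the clasps from the new member to the old ones have the given types.
\end{prop}

\begin{proof}
Let $\mathcal C$ and $\mathcal D$ be the unions of the sets $g_j(C)$ and $\Delta(g_j)$ respectively. For distinct $q_1,q_2\in\Sp^n$, let $\Omega(q_1,q_2)$ be the intersection of $Q(\C)$ with its tangent hyperplanes at $q_1$ and $q_2$. This is an irreducible quadric of dimension $n-2$ which determines the pair $\{q_1,q_2\}$. A closed set of codimension at least two therefore contains $\Omega(q_1,q_2)$ for only finitely many pairs. Choose $q_l\in c_{j_l}$ away from the existing crossings, with $q_1\neq\pm q_2$ and $\Omega(q_1,q_2)\not\subset\mathcal D$.

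Take $\gamma\in\Mob$ sending two points $p_1,p_2\in C(\R)$ to $q_1,q_2$. By Lemma~\ref{lem:clasp}, there are clasps $A_l$ of the given types such that $L_{j_l}\circ dA_l$ and $d(\gamma\chi_{p_l})_0$ differ by an element of $\mathrm{SL}(T_{q_l}\Sp^n)$. By Lemma~\ref{lem:frames}, there is an orientation-preserving birational diffeomorphism $g$ with
\[
g(p_l)=q_l,\qquad d(g\chi_{p_l})_0=L_{j_l}\circ dA_l\qquad(l=1,2).
\]
We now make three arbitrarily small perturbations.

First, replace $g$ by $g\nu$, where $\nu\in\Mob$ is general and close to the identity. The conic $\nu(C)$ misses the indeterminacy locus of $g$, which has codimension at least two. Moreover, $\nu(\Delta_0)$ contains the image of none of the finitely many divisors contracted by $g^{-1}$. Hence $\Delta(g\nu)$ contains no divisor, and the new map $g$ is tame.

Second, move $p_2$ slightly along $C(\R)$ so that $\Omega(g(p_1),g(p_2))\not\subset\Delta(g)$. Then compose $g$ on the left with a M\"obius transformation close to the identity to restore the equalities $g(p_l)=q_l$. Now $\Omega=\Omega(q_1,q_2)$ is contained neither in $\mathcal D$ nor in $\Delta(g)$.

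Third, choose real coordinates in which $Q=\{|x|^2=st\}$, $q_1=[1:0:0]$ and $q_2=[0:1:0]$. The connected group $\C^*\times\mathrm{SO}_n(\C)$ acts by $[s:t:x]\mapsto[cs:c^{-1}t:Rx]$. Apart from the fixed points $q_1$ and $q_2$, its orbits are
\[
\{st\neq0\},\qquad\{s=0,\ t\neq0,\ x\neq0\},\qquad\{t=0,\ s\neq0,\ x\neq0\},\qquad\Omega,
\]
of dimensions $n$, $n-1$, $n-1$ and $n-2$. The only real points of $\{st=0\}$ are $q_1$ and $q_2$, so the curves $\mathcal C$ and $g(C)$ meet the last three orbits in finite sets. The sets $\mathcal D$ and $\Delta(g)$ have dimension at most $n-2$ and contain none of these orbits. We may thus apply Kleiman's theorem in each orbit. After composing $g$ on the left with a general real element close to the identity, we have
\[
g(C)\cap\mathcal D\subset\{q_1,q_2\},\qquad\mathcal C\cap\Delta(g)\subset\{q_1,q_2\}.
\]

Finally, the values of a M\"obius vector field at two distinct points are arbitrary. Choose $\xi$ so that $A_{q_l}$ has the same translation part as $A_l$. Its linear part is close to that of $A_l$, so it is a clasp of the same type.
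\end{proof}

\subsection{The link of a configuration.}

Given a configuration and $\eps>0$, put $Z^j=g_j^\eps(Z_\eps)$. For a $(k-1)$-cycle $\alpha$ in $B$, let $\alpha^j$ be the $k$-cycle of $Z^j$ corresponding to $\Sp^1\times\alpha$.

\begin{prop}\label{prop:link}
For all sufficiently small $\eps>0$, the following hold.
\begin{enumerate}
\item The maps $g_j^\eps$ satisfy \eqref{eq:star}.
\item For $i\neq j$, we have
\[
\lk(\alpha^i,\alpha'^{\,j})=\pm\sum_{q\in c_i\cap c_j}\ell_{A_q}(\alpha,\alpha'),
\]
where the sign depends only on $k$ and on the orientation conventions.
\item The longitude $\lambda$ of each $Z^i$ is null-homotopic in $\Sp^n\setminus\bigcup_jZ^j$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Suppose that \eqref{eq:star} fails for a pair $(i,j)$ at points $t_\eps\in T_\eps$, along a sequence $\eps\to0$. We may assume that $t_\eps$ converges to a point $p\in C$. If $g_i(p)\notin\Delta(g_j)$, then $(g_j^\eps)^{-1}g_i^\eps$ is defined at $t_\eps$ for small $\eps$, and its values converge to a point outside $\Delta_0$. This is impossible, since the sets $\Delta_\eps$ form a closed family.

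Hence $p$ is real and $q=g_i(p)$ is a crossing. Write $t_\eps=\chi_p(\theta_\eps,\eps\beta_\eps)$, with $\theta_\eps\in\C$ tending to $0$ and $\beta_\eps\in B$. The map $(g_j^\eps)^{-1}g_i^\eps$ is defined at $t_\eps$, and its value is close to a real point of $C$, where $z_1^2+z_2^2\neq0$. As this value lies in $\Delta_\eps$, its coordinate $y_\eps$ belongs to $\eps B_\C$. If $\theta_\eps/\eps$ has a bounded subsequence, then \eqref{eq:taylor} contradicts (C2) in the limit. Otherwise, \eqref{eq:taylor} shows that $y_\eps/\theta_\eps$ tends to the nonzero real vector $\kappa$, whereas $|y_\eps/\theta_\eps|^2=2\eps^2/\theta_\eps^2$ tends to $0$. This is again a contradiction.

(2) The cycle $\alpha^i$ bounds the chain $g_i^\eps\{y\in\eps D_\alpha\}$, which lies within $O(\eps)$ of $c_i$. By (C1), the circles $c_i$ and $c_j$ have distinct tangents at each crossing. The chain can therefore meet $Z^j$ only within $O(\eps)$ of the crossings. After rescaling by $1/\eps$, formula \eqref{eq:taylor} identifies the contribution of $q$ with $\ell_{A_q}(\alpha,\alpha')$. The sign is the same everywhere because the $g_j$ preserve orientation.

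(3) Let $\Gamma=\bigcup_jc_j$. There is a constant $K_0$ such that the open $K_0\eps$-neighbourhood $U_\eps$ of $\Gamma$ contains the link. For small $\eps$, the set $\Sp^n\setminus U_\eps$ is a deformation retract of $\Sp^n\setminus\Gamma$, since $\Gamma$ is compact and semialgebraic. It is simply connected because $\Gamma$ is a graph and $n\geq5$.

Consider the circles $\lambda_t=g_i^\eps\{y=\eps ty_0\}$ for $1<t\leq R$. They miss $Z^i$, and $\lambda_t$ is a longitude when $t$ is close to $1$. For fixed $R$ and small $\eps$, they also miss every $Z^j$ with $j\neq i$: the limiting argument of (1) would otherwise contradict (C3). By (C1) and \eqref{eq:taylor}, there are constants $K_1,K_2>0$, independent of $R$, such that the distance from $\lambda_R$ to $\Gamma$ is at least $(K_1R-K_2)\eps$ for small $\eps$. If $R$ is chosen large enough, then $\lambda_R$ lies in $\Sp^n\setminus U_\eps$, where it is null-homotopic.
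\end{proof}

\section{Topology of the surgered manifolds.}

\subsection{A parallelisable coboundary.}

Fix a configuration with $m$ members and a small $\eps>0$, and let $M$ be the surgered manifold. Put $\eta=(-1)^{k-1}$. The intersection form of $B$ on $H$ is $\eta$-symmetric and unimodular, and $\alpha_1$ and $\alpha_2$ are isotropic. Let $J$ be the orthogonal sum of $m$ copies of this form. Let $\Lambda$ be the $\eta$-symmetric form on $H^m$ whose block $(i,j)$ is $\lk(\alpha^i,\alpha'^{\,j})$ for $i\neq j$, and whose diagonal blocks vanish.

\begin{prop}\label{prop:topology}
The manifold $M$ is simply connected and bounds a parallelisable manifold $W$. There is a sign, depending only on $k$ and on the orientation conventions, such that the form $\Psi=J\pm2\Lambda$ satisfies
\[
H_k(M;\Z)\simeq\coker\Psi,\qquad H_q(M;\Z)=0\quad\text{for }q\neq0,k,n.
\]
If $k$ is odd, then $\sign W=\pm\sign\Psi$.
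\end{prop}

\begin{proof}
The fundamental group of the link complement is normally generated by the meridians and surjects onto $\pi_1(M)$. In $M$, each meridian is freely homotopic to the square of a longitude. Hence $\pi_1(M)$ is trivial by Proposition~\ref{prop:link}(3).

The Dehn surgery of Section~\ref{sec:standard} on the core of $V$ is equivalent to an integral surgery on two circles in $V$: the core with framing $0$, and a meridian with framing $\pm2$. This is the slam-dunk move \cite[\S5.3]{GS99}. Let $P$ be the $4$-manifold obtained from $V\times[0,1]$ by attaching the two corresponding $2$-handles. Attaching a copy of $B\times P$ to $\D^{n+1}$ along each $g_j^\eps(N)\approx B\times V$ gives a manifold $W$ with boundary $M$.

We check that the stable framing of $\D^{n+1}$ extends to $W$. Since $N$ lies in a ball of $\Sp^n$, the pullback of this framing to $N$ by $g_j^\eps$ is homotopic to the standard one. The complement of $\{z=0\}$ in $\Sp^n$ is the product of a circle and an open ball. On it, the standard framing is the product of the bounding framing of the circle and the framing of the ball. On $N=B\times V$, it is therefore the product of a stable framing of $B$ and the framing of $V$ as an unknotted solid torus in $\Sp^3$, with preferred longitude $\lambda$. The latter extends over $P$ because both surgery coefficients are even. Thus $W$ is stably parallelisable. Being connected with nonempty boundary, it is parallelisable.

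For $q>0$, excision gives
\[
H_q(W;\Z)\simeq H_{q-2}(B;\Z)^m\oplus H_{q-2}(B;\Z)^m,
\]
where the two summands correspond to the cores and to the meridians. This group vanishes unless $q$ is $2$, $k+1$ or $n-1$. Up to a sign depending only on the degrees, intersection numbers in $W$ are the linking numbers in $\Sp^n$ of the attaching cycles, pushed off along the framings.

A cycle of the form $\alpha\times(\text{meridian})$ bounds $\alpha\times\D^2$ inside its own tube. It does not link the cycles of the other tubes. In its own tube, it links $\alpha'\times(\text{core})$ and the push-off of $\alpha'\times(\text{meridian})$ with linking numbers $\pm\alpha\cdot\alpha'$ and $\pm2\alpha\cdot\alpha'$. Two core cycles in the same tube are unlinked. Indeed, we may compute in $N$, where they lie above disjoint parallel copies of $\eps B$ and bound disjoint unions of discs $\{y=\text{const}\}$ in $\D^{n+1}$. Finally, a core circle of $Z^i$ does not link $Z^j$, by Proposition~\ref{prop:link}(3).

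It follows that the pairing of $H_2(W)$ with $H_{n-1}(W)$ is unimodular. After changing the orientation of $W$ and that of the meridians if necessary, the form on $H_{k+1}(W)=H^m\oplus H^m$ is
\[
\Phi=\begin{pmatrix}\Lambda'&J\\J&2J\end{pmatrix},\qquad\Lambda'=\pm\Lambda.
\]
Put $\Psi=J-2\Lambda'$. As $J$ is unimodular, $\Psi$ has odd determinant, and row and column operations over $\Z$ show that $\Phi$ is injective with $\coker\Phi\simeq\coker\Psi$. The exact sequence of $(W,M)$ and Poincar\'e duality give the homology of $M$.

Suppose that $k$ is odd. On the second summand, $\Phi$ restricts to the nondegenerate form $2J$, of signature $0$. Its orthogonal complement is $\{(-2x,x)\}$, on which $\Phi$ restricts to $-2\Psi$. Hence $\sign\Phi=-\sign\Psi$.
\end{proof}

\subsection{Prescribing the form.}

Let $J_h$ be the orthogonal sum of $h$ copies of the matrix $\left(\begin{smallmatrix}0&1\\\eta&0\end{smallmatrix}\right)$.

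\begin{thm}\label{th:forms}
Let $k\geq2$, let $F$ be an integer matrix of size $2h\times2h$, and put
\[
G=J_h+4(F+\eta F^t).
\]
There is a closed $(k-1)$-connected manifold $M$ of dimension $2k+1$ such that:
\begin{enumerate}
\item $M$ has a rational model;
\item $H_k(M;\Z)\simeq\coker G$, and $H_q(M;\Z)=0$ for $q\neq0,k,2k+1$;
\item $M$ bounds a parallelisable manifold, whose signature is $\pm\sign G$ when $k$ is odd.
\end{enumerate}
\end{thm}

\begin{proof}
Orient $B$ so that $\alpha_1\cdot\alpha_2=1$. Start with a configuration of $h$ members without crossings. Its form $\Psi$ is $J_h$ on $H^h$. Write $F$ as a sum of terms $\pm x\otimes x'$, where $x$ and $x'$ are coordinate functions on $H^h$, possibly equal.

For each term, add one member by Proposition~\ref{prop:add}, with crossings on the initial circles to which $x$ and $x'$ belong. Let $\alpha_1,\alpha_2$ be the basis of the new copy of $H$. By Proposition~\ref{prop:link}(2), the two types can be chosen so that, on $H^h$,
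\[
\Psi(\alpha_1,\cdot)=2sx,\qquad\Psi(\alpha_2,\cdot)=2s'x',
\]
for any prescribed signs $s$ and $s'$. The added members do not cross each other, so their copies of $H$ are mutually orthogonal for $\Psi$. Each is unimodular, of signature $0$ when $k$ is odd, and can be split off.

Splitting off one such copy replaces $v\in H^h$ by
\[
v-2s\,x(v)\,\alpha_2-2\eta s'x'(v)\,\alpha_1.
\]
This changes the form on $H^h$ by $-4ss'(x\otimes x'+\eta\,x'\otimes x)$ and leaves the pairings with the other added copies unchanged. With suitable signs, $\Psi$ is therefore isomorphic to the orthogonal sum of $G$ and copies of $J_1$.

Let $M$ be the surgered manifold for small $\eps$. It has a rational model by Proposition~\ref{prop:link}(1) and Theorem~\ref{th:gluing}. The other assertions follow from Proposition~\ref{prop:topology} and the Hurewicz theorem.
\end{proof}

\section{Rational models of homotopy spheres and of some $5$-manifolds.}

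\subsection{Homotopy spheres bounding parallelisable manifolds.}

\begin{thm}\label{th:spheres}
Let $n\geq5$ and $\Sigma\in bP_{n+1}$.
\begin{enumerate}
\item If $n\equiv3\pmod4$, then $\Sigma$ has a rational model.
\item Otherwise, $\Sigma$ has a projective rational model.
\end{enumerate}
\end{thm}

The standard sphere is the real locus of the rational variety $Q$, which settles the case of even $n$. We treat the two odd cases separately.

\subsubsection{Case of dimension $n\equiv3\pmod4$.}

Here $k\geq3$ is odd and $\eta=1$.

\begin{lem}\label{lem:E8}
The lattice $E_8$ has a basis whose Gram matrix is $J_4+4(F+F^t)$ for some integer matrix $F$.
\end{lem}

\begin{proof}
We first recall why $E_8$ is isomorphic to $J_4$ over the $2$-adic integers $\Z_2$. On an even unimodular $\Z_2$-lattice of rank at least three, the quadratic form $x\cdot x/2$ has a nontrivial zero modulo $2$. This zero is nonsingular, so it lifts to a primitive isotropic vector, and a hyperbolic plane splits off. After splitting three planes off $E_8\otimes\Z_2$, we are left with an even lattice of rank two whose determinant is $-1$ up to the square of a unit. It is isotropic, hence hyperbolic.

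The map $\mathrm{GL}_8(\Z)\to\mathrm{GL}_8(\Z/4)$ is onto, since it is onto for $\mathrm{SL}_8$ and the units of $\Z/4$ are $\pm1$. Thus $E_8$ has a basis congruent modulo $4$ to a hyperbolic basis of $E_8\otimes\Z_2$. Its Gram matrix is congruent to $J_4$ modulo $4$, and its diagonal entries are divisible by $8$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:spheres}, case $n\equiv3\pmod4$]
Up to orientation, $\Sigma$ bounds a parallelisable manifold of signature $8t$ with $t\geq0$. If $t=0$, then $\Sigma$ is standard. Otherwise, apply Theorem~\ref{th:forms} to the orthogonal sum $G$ of $t$ copies of the matrix of Lemma~\ref{lem:E8}. As $G$ is unimodular, the resulting manifold $M$ is a homotopy sphere. Suitably oriented, it bounds a parallelisable manifold of signature $8t$. Hence $M\approx\Sigma$.
\end{proof}

\subsubsection{Case of dimension $n\equiv1\pmod4$.}

In this case, Milnor's description of the boundary of a plumbing \cite{Mil59} can be used directly as an algebraic gluing. For a non-isotropic vector $x$, write
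\[
\rho_x(y)=y-2\,\frac{\langle x,y\rangle}{|x|^2}\,x.
\]

\begin{proof}[Proof of Theorem~\ref{th:spheres}, case $n\equiv1\pmod4$]
Write $n=2m-1$. It suffices to treat the Kervaire sphere. The map $x\mapsto\rho_x$ is a clutching function for $T\Sp^m$, since $\rho_x$ is the derivative of the inversion at a unit vector $x$. The boundary of the plumbing of two tangent disc bundles is therefore obtained by gluing $\D^m\times\Sp^{m-1}$ to $\Sp^{m-1}\times\D^m$ through
\[
\sigma(x,y)=\big(\rho_{y'}(x),\,y'\big),\qquad y'=\rho_x(y).
\]

In the affine quadric $\{|x|^2+|y|^2=1\}\subset\A^m\times\A^m$, consider the open sets $U=\{|y|^2\neq0\}$ and $U'=\{|x|^2\neq0\}$. The formula for $\sigma$ defines an automorphism of $U\cap U'$ which preserves $t=|x|^2$. Glue $U$ to $U'$ through this automorphism, and call the result $X$. The morphism $t\colon X\to\A^1$ is affine, because the inverse images of $\A^1\setminus\{1\}$ and $\A^1\setminus\{0\}$ are $U$ and $U'$. Hence $X$ is a smooth affine rational variety.

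The real locus of $X$ is the union of $\{t\leq1/2\}\approx\D^m\times\Sp^{m-1}$ and $\{t\geq1/2\}\approx\Sp^{m-1}\times\D^m$, glued through $\sigma$. It is thus the Kervaire sphere, and Lemma~\ref{lem:completion} gives a projective rational model.
\end{proof}

\subsection{Simply connected $5$-manifolds.}

\begin{thm}\label{th:five}
Let $M$ be a closed simply connected $5$-manifold such that $H_2(M;\Z)$ is finite of odd order. Then $M$ has a rational model.
\end{thm}

\begin{proof}
Any such manifold is spin, since its second cohomology group modulo $2$ vanishes. By Smale \cite{Sma62}, a closed simply connected spin $5$-manifold is determined up to diffeomorphism by its second homology group, and the torsion of this group is the sum of two isomorphic groups. Write
\[
H_2(M;\Z)\simeq\bigoplus_{i=1}^h(\Z/q_i)^2.
\]
The $q_i$ are odd, and we choose their signs so that $q_i\equiv1\pmod4$. For $k=2$ we have $\eta=-1$, and the orthogonal sum $G$ of the matrices $q_iJ_1$ is of the form $J_h+4(F-F^t)$. The manifold given by Theorem~\ref{th:forms} is simply connected with second homology group $H_2(M;\Z)$. It is therefore diffeomorphic to $M$.
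\end{proof}

\end{document}
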